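\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\title{Lower bounds for the volume of klt varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Q{\text{\bf Q}}
\def\C{\text{\bf C}}
\def\P{\text{\bf P}}
\def\Cb{\overline{C}}
\def\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

We give an explicit lower bound, in every dimension, for the volume of a klt
projective variety with ample canonical class. It shows that Totaro's
examples of small volume are optimal up to squaring, on a logarithmic scale.
We also give an explicit lower bound for exceptional klt Fano varieties.

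Let $s_0,s_1,\ldots=2,3,7,43,\ldots$ be Sylvester's sequence, and put
$u_n=s_n-1$. Totaro constructed a klt $n$-fold with ample canonical class, and
an exceptional klt Fano $n$-fold, each with volume asymptotic to
$4^{n+1}u_{n+2}^{-n}$, and he conjectured that these volumes are minimal
\cite{Totaro}. For pairs with standard coefficients, Koll\'ar's conjectural
minimum is $u_{n+2}^{-n}$ \cite{Kollarlog}. Positive lower bounds exist by
Hacon-M\textsuperscript{c}Kernan-Xu \cite{HMX} and Birkar \cite{Birkar}.
There are explicit results for surfaces \cite{AL,LL}, but I know of no
published explicit bound for either of Totaro's problems in arbitrary
dimension.

We prove that the volume is at least
$$u_{n+2}^{-2n},$$
the square of Koll\'ar's number, for all log canonical pairs with standard
coefficients and ample log canonical class (Theorem \ref{ample}). Moreover,
the minimum volume of these pairs has an exact rate of decay: it is
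$u_{n+2}^{-(\gamma+o(1))n}$ for a constant $\gamma$ between 1 and 2
(Theorem \ref{limit}). For exceptional klt Fano varieties, we prove the lower
bound $u_{n+2}^{-n(n+4)}$ (Theorem \ref{fano}). We do not determine the exact
minima, nor do we prove the expected value $\gamma=1$.

The proof takes place on the affine cone over the variety and uses
inhomogeneous functions there. Suppose that the volume is very small.
A logarithmic Gauss map shows that the successive minima of the cone, in the
sense of Ambro and Ito \cite{AI}, cannot all be of comparable size. A large gap
between two minima produces a subvariety of the cone, as in the work of
Nakamaye \cite{Nakamaye} and Hwang-Keum \cite{HK}. That subvariety degenerates
to the cone over a pair of lower dimension, and so induction limits the size of
the gap. The resulting recursion resembles Hensley's argument for lattice
simplices \cite{Hensley}.

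\section{Background}

We work over $\C$. Sylvester's recurrence says that $u_0=1$ and
$u_{n+1}=u_n(u_n+1)$. So $u_{n+1}\geq u_n^2$, and $2^{-n}\log u_n$ has a finite
positive limit.

We use \cite{Kollarsings} for singularities of pairs and \cite{BCHM} for the
minimal model program. A {\it standard pair }is a projective lc pair whose
coefficients are 1 or of the form $1-1/r$ with $r$ a positive integer. If $D$
is a component with coefficient 1 in a standard pair, then its normalization
$D^{\nu}$, with the different, is again a standard pair. For Weil
$\Q$-divisors, $D\preceq D'$ means that $D'-D$ is $\Q$-linearly equivalent to
an effective $\Q$-divisor.

For an ample $\Q$-divisor $H$ on a projective variety $V$, let
$\eps(H)=\inf_{\Gamma\ni p} H\cdot\Gamma/\mult_p\Gamma$ be the {\it Seshadri
constant }at a very general point $p$. We have $H^{\dim V}\geq \eps(H)^{\dim V}$.
For a finite-dimensional space $W$ of rational functions on $V$, let $s(W)$ be
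the largest $s$ such that $W$ generates $s$-jets at a general point. For a
sequence of such spaces with $W_lW_m\subset W_{l+m}$, put
$\eps(W_\bullet)=\limsup s(W_m)/m$. This can be computed along the multiples of
any positive integer. It is monotone under inclusions, and it does not change
if each $W_m$ is multiplied by a nonzero rational function, or pulled back by a
dominant generically finite map. For $V$ normal and
$W_m=H^0(V,\lfloor mH\rfloor)$, it equals $\eps(H)$
\cite[Theorem 5.1.17]{Lazarsfeld}.

Let $N=\dim V$. Let $B_\lambda$ be the intersection of the supports of all
effective $D\sim_{\Q}H$ with $\mult_pD>\lambda$. The {\it successive minima }of
$H$ are
$$\lambda_j=\min\{\lambda\geq 0:\dim_pB_\lambda\geq j\}\qquad(1\leq j\leq N).$$
They do not depend on the very general point $p$, and
$\eps(H)=\lambda_1\leq\cdots\leq\lambda_N$. (Ambro and Ito number them in the
opposite order.) The next result is in \cite[section 3]{AI}. Part (b) comes from
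the differentiation argument of Ein-K\"uchle-Lazarsfeld and Nakamaye
\cite{EKL,Nakamaye}.

\begin{theorem}
\label{minima}
(a) We have $H^N\leq N!\,\lambda_1\cdots\lambda_N$.

(b) If $F$ is an irreducible component of $B_\lambda$ through $p$, then
$\mult_FD\geq \mult_pD-\lambda$ for every effective $D\sim_{\Q}H$.
\end{theorem}

Call $F$ a {\it pure lc center }of a pair if, near the generic point of $F$,
the pair is lc with a unique lc place, and that place has center $F$. We need
Kawamata's subadjunction theorem in the following form.

\begin{theorem}
\label{subadj}
Let $F$ be a pure lc center of a projective pair $(V,B)$ with $B$ an effective
$\Q$-divisor, and let $H$ be an ample $\Q$-divisor. Then
$(K_V+B+H)|_{F^\nu}\sim_{\Q}K_{F^\nu}+\Theta$ with $\Theta$ effective. We can
take $\Theta$ to have coefficient at least 1 along every prime divisor $Q$ that
maps into the center of some other non-klt place of $(V,B)$.
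\end{theorem}

\begin{proof}
The first assertion is \cite{Kawamata}, \cite[Theorem 8.6.1]{Kollaradj}.
There, $\Theta$ is at least the discriminant of $E\to F^\nu$, where $E$ is the
lc place on a log resolution. Let $E'$ be the union of the other divisors of
coefficient at least 1 on the resolution. By the Koll\'ar-Shokurov
connectedness theorem, $E\cup E'$ has connected fibers over $V$. So the fiber
of $E$ over each point of $Q$ meets $E'$. Hence a component of $E\cap E'$ maps
onto $Q$, and the discriminant has coefficient at least 1 along $Q$.
\end{proof}

\section{The volume bounds}

\begin{theorem}
\label{ample}
Let $(X,\Delta)$ be a standard pair of dimension $n\geq 1$ with $K_X+\Delta$
ample. Then $\eps(K_X+\Delta)\geq u_{n+2}^{-2}$. In particular,
$$\vol(K_X+\Delta)\geq \frac{1}{(s_{n+2}-1)^{2n}}.$$
\end{theorem}

This applies to all klt varieties with ample canonical class. For $n=1$, the
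degree is at least $1/42$ by Hurwitz's classical computation, and so only
$n\geq 2$ needs a proof.

\begin{theorem}
\label{limit}
Let $v_n$ be the infimum of the volumes in Theorem \ref{ample}. Then
$$\gamma=\lim_{n\to\infty}\frac{\log(1/v_n)}{n\log u_{n+2}}$$
exists, and $1\leq\gamma\leq 2$.
\end{theorem}

Recall that a klt Fano variety $X$ is {\it exceptional }if $(X,D)$ is klt for
all effective $D\sim_{\Q}-K_X$.

\begin{theorem}
\label{fano}
Let $X$ be an exceptional klt Fano variety of dimension $n\geq 2$. Then
$\eps(-K_X)\geq u_{n+2}^{-(n+4)}$. In particular,
$$\vol(-K_X)\geq \frac{1}{(s_{n+2}-1)^{n(n+4)}}.$$
\end{theorem}

Combined with Totaro's examples, these results show that the minimum volume $v$
in either of his problems satisfies $\log_2\log_2(1/v)=n+O(\log n)$.

We start with a reduction to the klt case. For a standard pair with
$K_X+\Delta$ big, let
$$R(X,\Delta)=\bigoplus_{m\geq 0}H^0(X,\lfloor m(K_X+\Delta)\rfloor)z^m
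\subset\C(X)[z].$$
Take a log resolution, with boundary the birational transform of $\Delta$ plus
the reduced exceptional divisor. Replace each coefficient 1 by $1-1/r$ with $r$
large, and pass to the canonical model. This gives a klt standard pair
$(X',\Delta')$ birational to $X$, with $K_{X'}+\Delta'$ ample and
\begin{equation}
\label{reduction}
R(X',\Delta')\subset R(X,\Delta).
\end{equation}
So it is enough to treat klt pairs in Theorems \ref{ample} and \ref{limit}.

\section{The cone and its volume form}
\label{cone}

We consider two cases together. In the {\it canonical case}, $(X,\Delta)$ is a
klt standard pair with $L=K_X+\Delta$ ample. In the {\it Fano case}, $X$ is an
exceptional klt Fano variety, $\Delta=0$, and $L=-K_X$. Upper signs will refer
to the canonical case and lower signs to the Fano case.

Let $n=\dim X\geq 1$ and $N=n+1$. Put $R=\bigoplus_m H^0(X,\lfloor mL\rfloor)z^m$
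and $C=\Spec R$. Let $\Cb=C\cup H$ be the projective cone. The divisor $H$ at
infinity is $\Q$-Cartier and ample, with $H^0(\Cb,mH)=R_{\leq m}$, and so
$H^N=L^n$. From now on, $\lambda_1\leq\cdots\leq\lambda_N$ are the successive
minima of $H$ on $\Cb$, and
$$a=1/\lambda_1,\qquad r_j=\lambda_j/\lambda_1.$$

Let $\Lambda_k$ be the supremum of 1 and the numbers $a$, over all cones of
dimension at most $k$ in the canonical case. Thus $\Lambda_1=1$. By
(\ref{reduction}), every standard pair $(V,B)$ of dimension $k-1\geq 1$ with
$K_V+B$ big satisfies
\begin{equation}
\label{induct}
\eps(R(V,B)_{\leq\bullet})\geq 1/\Lambda_k.
\end{equation}

Let $P\to\Cb$ be the weighted blow-up of the vertex, with exceptional divisor
$Z$. Then $P\to X$ is a Seifert $\P^1$-bundle with disjoint sections $Z$ and
$H$, and $H-Z$ is $\Q$-linearly equivalent to the pullback of $L$. Write
$K_X=\dv(\eta)$ for a rational $n$-form $\eta$, and define
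$$\omega=z^{\mp 1}\,\eta\wedge\frac{dz}{z}.$$

A {\it valuation }will mean a positive integer multiple of $\ord_E$, for a
prime divisor $E$ on some birational model. For a rational top form $\omega$,
put $A_\omega(\ord_E)=1+\ord_E\omega$, and extend this linearly to multiples.
Let $A_X$ be the log discrepancy function of $(X,\Delta)$. A valuation $v$ of
$C$ restricts either trivially to $\C(X)$, or to a valuation; write $v_X$ for
the restriction. We have
\begin{equation}
\label{disc}
v(Z)-v(H)=v(z)-v_X(L),\qquad
A_\omega(v)\geq A_X(v_X)\pm\big(v(H)-v(Z)\big).
\end{equation}
Indeed, if $v_X$ is a multiple of $\ord_Q$ and $y$ is a local equation of $Q$,
then $\eta\wedge dz/z$ is $y^{1+\ord_Q\eta}$ times a logarithmic form. Equality
holds when $v$ is $G_m$-invariant. If $v_X$ is trivial, then $v$ comes from a
divisor on $P$, and $A_\omega=1$ for such divisors other than $Z$ and $H$.

It follows that $\omega$ has no zeros or poles on $C$. Also, $\dv(\omega)$ on
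$\Cb$ is $0$ in the canonical case and $-2H$ in the Fano case. So
$K_{\Cb}+H\sim\pm H$. In the canonical case, $A_\omega(\ord_Z)=-1$, and so
the vertex is not klt.

Subvarieties through a very general point inherit a volume form.

\begin{lemma}
\label{forms}
Let $F\subset\Cb$ be a positive-dimensional subvariety through a very general
point. There is a resolution $F'\to F$ mapping to $P$, on which the pullback
$H'+Z'$ of $H+Z$ has simple normal crossing support, and there is a nonzero
rational top form $\omega_F$ on $F'$, such that every valuation $v$ of $F$
satisfies the following.

(a) In the canonical case, $A_{\omega_F}(v)\geq v(H)-v(Z)$, and
$A_{\omega_F}(v)\geq 1$ if $v(Z)=0$.

(b) In the Fano case, suppose that all log discrepancies of $X$ are at least
$\delta$, where $0<\delta\leq 1$. If $A_{\omega_F}(v)\leq 0$, then
$v(H)\geq\delta$.
\end{lemma}

\begin{proof}
For $F=\Cb$ and $\omega_F=\omega$, this follows from (\ref{disc}) and the
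remarks after it.

In general, by stratifying the Hilbert scheme of $P$, we can choose the
resolutions $F'$ to be fibers of countably many smooth projective families
$\mathcal{F}\to S$ over smooth bases, with morphisms $\mathcal{F}\to P$ such
that the inverse image of $H+Z$ has relative simple normal crossings. A very
general point avoids the images of the non-dominant families, and it is a
regular value for the others. So we can cut down $S$, keeping the given fiber
$F'$, until $\mathcal{F}\to P$ is \'etale at the generic point of $F'$.

Pull back $\omega$, divide by a local generator of $K_S$, and restrict to $F'$.
The resulting form $\omega_F$ is regular outside $H'+Z'$. A component $Q$ of
$H'+Z'$ is cut out transversely by a divisor $E\subset\mathcal{F}$. We have
$\ord_Q\omega_F\geq\ord_E\omega$, and the multiplicities of $H$ and $Z$ along
$Q$ and $E$ agree. Since $\ord_E$ restricts to a valuation of $C$ with the same
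value of $A_\omega$, the assertions hold for $\ord_Q$. They follow for all
valuations because $H'+Z'$ has simple normal crossing support.
\end{proof}

\section{Cutting down log canonical centers}

The next lemma is a version of the Angehrn-Siu method \cite{AS}, with Helmke's
way of counting multiplicities \cite{Helmke}.

\begin{lemma}
\label{cut}
Let $\xi$ be a smooth point of $\Cb$ of codimension $r$, not necessarily
closed, and measure dimensions in $\Spec O_\xi$. Let
$0<\mu_1\leq\cdots\leq\mu_r$. Suppose that for each $i$ there are effective
$\Q$-divisors $\Q$-linearly equivalent to $H$, with multiplicity at least
$\mu_i$ at $\xi$, whose intersection has dimension less than $i$. Let $D_0$ be
an effective $\Q$-divisor which is klt at $\xi$. Then, for $1\leq j\leq r$ and
any rational number
$$t>\frac{j}{\mu_j}+\sum_{i>j}\frac{1}{\mu_i},$$
there is an effective $D\sim_{\Q}tH$ such that $(\Spec O_\xi,D_0+D)$ is lc with
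a unique lc place, whose center has dimension less than $j$.
\end{lemma}

\begin{proof}
Let $\mathfrak{a}_i$ be the $\Q$-ideal generated by finitely many of the given
divisors, chosen so that its zero set has dimension less than $i$. For
$i=r,r-1,\ldots,j$ in turn, let $c_i\geq 0$ be the lc threshold at $\xi$ of
$\mathfrak{a}_i$ with respect to $(D_0,\prod_{l>i}\mathfrak{a}_l^{c_l})$.
After step $i$, there is an lc center of dimension less than $i$.

I claim that $\sigma_i:=\sum_{l=j}^ic_l\mu_l$ is at most $i$. The pair obtained
before step $i$ stays lc after adding $\mathfrak{m}_\xi^{\sigma_i}$. This proves
the claim for $i=r$. For $i<r$, that pair has an lc center of some dimension
$e\leq i$. Suppose that $\sigma_i>e$, and replace $\mathfrak{m}_\xi^e$ by $e$
general divisors through $\xi$. An intersection of lc centers is a union of lc
centers, and so $\xi$ becomes an lc center. But the pair stays lc after adding
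$\mathfrak{m}_\xi^{\sigma_i-e}$, a contradiction.

By summation by parts, the claim gives
$\sum c_i\leq j/\mu_j+\sum_{i>j}1/\mu_i$. Replace the ideals by averages of
general members. Since $D_0$ is klt, tie-breaking
\cite[Proposition 8.7.1]{Kollaradj} at the minimal lc center completes the proof
without changing $D_0$.
\end{proof}

\begin{lemma}
\label{center}
Suppose that $1\leq k<N$ and $\lambda_{k+1}>\lambda_k+\lambda_1$. Then a very
general point $p\in\Cb$ lies on a $k$-dimensional subvariety $F$ with these
properties.

(a) For every rational $t>\sum_{j>k}1/(\lambda_j-\lambda_k)$, there is an
effective $D\sim_{\Q}tH$ such that $F$ is a pure lc center of $(\Cb,D)$.

(b) $\eps(H|_F)\leq\lambda_1$.

(c) $H^k\cdot F\leq H^N/\prod_{j>k}(\lambda_j-\lambda_k)$.
\end{lemma}

\begin{proof}
Let $F$ be a $k$-dimensional component of $B_{\lambda_k}$ through $p$. Fix a
small $\rho>0$. For $j>k$, the divisors that define $B_{\lambda_j-\rho}$ have
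multiplicity at least $\lambda_j-\lambda_k-\rho$ along $F$, by Theorem
\ref{minima}. Their intersection has dimension less than $j$ near $p$, hence
near a general point of $F$. So (a) follows from Lemma \ref{cut} at the generic
point of $F$.

For (c), intersect with general such divisors for $j=N,\ldots,k+1$, discarding
at each step the components that do not contain $F$. We end with $F$, counted
with multiplicity at least $\prod_{j>k}(\lambda_j-\lambda_k-\rho)$, and the
$H$-degree is at most $H^N$.

For (b), a very general point $p'$ of $F$ is also very general in $\Cb$. So it
lies on a curve $\Gamma$ with $H\cdot\Gamma<(\lambda_1+\rho)\mult_{p'}\Gamma$.
Each divisor defining $B_{\lambda_{k+1}-\rho}$ has multiplicity greater than
$\lambda_1+\rho$ at $p'$, and so it contains $\Gamma$. Near $p'$, this base
locus is equal to $F$. Thus $\Gamma\subset F$.
\end{proof}

\section{Comparing the Seshadri constants of $X$ and its cone}

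Put $T=\sum_i1/\lambda_i$ and $T_j=j/\lambda_j+\sum_{i>j}1/\lambda_i$. All these
numbers are at most $Na$.

\begin{lemma}
\label{functions}
The homogeneous elements of $R$ of degree at most $2T+1$ generate the function
field of $C$. There are algebraically independent homogeneous elements
$x_1,\ldots,x_N\in R$ with $\deg x_j\leq T+T_j+1$.
\end{lemma}

\begin{proof}
Let $D\sim_{\Q}tH$ be effective. Suppose that its non-klt locus contains two
smooth points $p\neq p'$ of $C$, with $p$ isolated. For an integer $m>t$, Nadel
vanishing gives a section of $K_{\Cb}+mH$ which is zero at $p'$ and not at $p$.
Dividing by $\omega$, we get an element of $R_{\leq m}$ that separates the two
points.

Now let $p\neq p'$ be any two very general points. Lemma \ref{cut} makes $p'$ an
isolated non-klt point, for any $t>T$. If the resulting divisor is klt at $p$,
apply the lemma again at $p$. In either case, $R_{\leq 2T+1}$ separates $p$ and
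$p'$. This proves the first assertion.

Suppose that $x_{j+1},\ldots,x_N$ have been chosen. Let $G$ be the
$j$-dimensional component of their common level set through a very general point
$p'$. For any rational $t>T_j$, Lemma \ref{cut} gives $D_0\sim_{\Q}tH$ whose
non-klt locus contains $p'$ and has dimension less than $j$ there. So $D_0$ is
klt at a very general point $p\in G$. Applying the lemma at $p$, we obtain a
function of degree at most $T+T_j+1$ which is not constant on $G$. Let $x_j$ be
a homogeneous component of this function which is not constant on $G$.
\end{proof}

\begin{lemma}
\label{gauss}
Let $w_j=N+1+2j$ and $d=N+2+\sum_{j=1}^Nw_j/\lambda_j$. Then $\eps(L)\geq 1/d$.
As a result,
\begin{equation}
\label{mink}
a\leq N!\,(d/a)^n\,r_1\cdots r_N.
\end{equation}
\end{lemma}

\begin{proof}
Take $x_1,\ldots,x_N$ from Lemma \ref{functions}. Let $g$ run through a
homogeneous basis for the elements of positive degree at most $2T+1$. The Jacobian
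$J=dx_1\wedge\cdots\wedge dx_N/\omega$ is a nonzero element of $R$ of degree
$\sum\deg x_j\pm1$. Define $J_{i,g}\in R$ in the same way, with $g$ in place of
$x_i$. Then
$$\varphi_{i,g}:=\frac{\partial\log g}{\partial\log x_i}=\frac{x_iJ_{i,g}}{gJ}$$
is a ratio of two homogeneous elements of the same degree. That degree is at
most
$$\sum_j(T+T_j+1)+(2T+1)+1=d.$$

Suppose that $\eps(L)<1/d$. Then a very general point $x\in X$ lies on a curve
$\Gamma$ with $dL\cdot\Gamma<\mult_x\Gamma$. The section
$x_iJ_{i,g}-\varphi_{i,g}(x)gJ$ vanishes at $x$, and so it vanishes on $\Gamma$.
Thus all the functions $\varphi_{i,g}$ are constant on $\Gamma$. It follows that
the general fibers of the logarithmic Gauss map $\Phi=(\varphi_{i,g})$ on $C$
have dimension at least 2.

We now use the classical argument that the fibers of a Gauss map are linear
\cite{GH}. Work near a general point, in the analytic coordinates $\log x_i$,
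with their flat connection $\nabla$. The tangent space to a fiber of $\Phi$ is
the common kernel of the Hessians $h_g=\nabla^2\log g$. Let $u,u'$ be vector
fields in this kernel, and let $y$ be any vector field. Differentiating
$h_g(u,u')=0$ along $y$ gives $(\nabla^3\log g)(u,u',y)=0$. Differentiating
$h_g(u',y)=0$ along $u$ then gives $h_g(\nabla_uu',y)=0$. So the fibers are
locally affine subspaces, and each $\log g$ is affine on them.

The functions $x_i$ and $g$ map $C$ birationally onto a subvariety of a torus.
The image of a component of a general fiber of $\Phi$ is algebraic, and it is
locally the exponential of an affine subspace. So its closure is a translate of
a subtorus, of dimension at least 2. Since $x_1$ is a character of the ambient
torus, a general level set of $x_1$ on $C$ is covered by rational curves.

On the other hand, let $v$ be a valuation with $v(x_1)=0$. Let $e=\deg x_1$, and
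let $D\sim_{\Q} eL$ be the divisor of $x_1$ on $X$. Then
$v(H)-v(Z)=v_X(D)/e$. If $v_X$ is nontrivial, (\ref{disc}) gives
$$A_\omega(v)\geq A_X(v_X)\pm v_X(D)/e>0,$$
where we use exceptionality in the Fano case. If $v_X$ is trivial, then $v$ does
not come from $H$ or $Z$, and again $A_\omega(v)>0$. So $\omega/dx_1$ is a
holomorphic top form on a smooth compactification of a general level set of
$x_1$, nonzero on each component. This is a contradiction.

Finally, $d^{-n}\leq L^n=H^N\leq N!\,a^{-N}r_1\cdots r_N$ by Theorem
\ref{minima}. This is (\ref{mink}).
\end{proof}

Note that $\sum w_j=2N(N+1)$. In particular, $d\leq 4N^2\max(a,1)$ for $N\geq 3$.

\section{Subvarieties of the cone}

Here is the inductive step. A $k$-dimensional center in the cone is controlled
by a standard pair of dimension only $k-1$.

\begin{lemma}
\label{sub}
Let $F\subset \Cb$ be a subvariety of dimension $k\geq 1$ through a very general
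point. Suppose that $F$ is a pure lc center of an effective $D\sim_{\Q}tH$. Let
$\partial$ be the sum of the prime divisors on $F^\nu$ that map into $H$ or, in
the canonical case, to the vertex. Let $\beta>t\pm1$ be a positive rational
number. Then
$$K_{F^\nu}+\partial\preceq\beta H|_{F^\nu}.$$
Moreover, $\eps(H|_F)\geq 1/(\beta\Lambda_k)$ in the canonical case, and also in
the Fano case if $\omega_F$ is regular on $F'$.
\end{lemma}

\begin{proof}
The first assertion is Theorem \ref{subadj} for $(\Cb,H+D)$. Let
$\partial_\infty$ and $\partial_0$ be the supports of $H'$ and $Z'$ on $F'$. In
the Fano case with $\omega_F$ regular, put $B=\partial_\infty$. Then $K_{F'}+B$
is big, because $H'$ is big. In the canonical case, Lemma \ref{forms} gives
$$\dv(\omega_F)+\partial_\infty+\partial_0\geq H'-Z'.$$
If $F$ is not $G_m$-invariant, then $F'\to X$ is generically finite onto its
image, and so the right side is big. Hence $K_{F'}+B$ is big for
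$B=\partial_\infty+(1-1/r)\partial_0$ with $r$ large.

For $k=1$, it follows that $\deg(K_{F^\nu}+\partial)\geq 1$, except when $F$ is
an orbit closure in the canonical case. In that case, $H\cdot F=1$ and
$\beta>1$. So $H\cdot F\geq1/\beta$ in all cases.

Let $k\geq 2$. No divisor on $F^\nu$ maps to the vertex, and so
$G=\dv(\omega_F)+\partial$ is effective on $F^\nu$. Put
$$W_m=\sum_{j=0}^m\omega_F^{-j}\,H^0(F^\nu,j(K_{F^\nu}+\partial))
\subset H^0(F^\nu,mG).$$
Since $G\preceq\beta H|_{F^\nu}$, it suffices to show that
$\eps(W_\bullet)\geq1/\Lambda_k$.

First suppose that $K_{F'}+B$ is big, as above. Since $H'$ is semiample with
support $\partial_\infty$, the divisor $B$ is $\Q$-linearly equivalent to a klt
boundary. So $(F',B)$ has a canonical model $(Y,B_Y)$ \cite{BCHM}. Since $H'$ is
big, some component $E$ of $H'$ is not contracted on $Y$. Then $(E^\nu,\Diff)$
is a standard pair of dimension $k-1$ with ample log canonical class.

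Let $S$ be the image of the residue map
$R(Y,B_Y)\to R_E:=R(E^\nu,\Diff)$. Because $K_Y+B_Y$ is ample, $R_E$ is finite
over $S$, the ring $S$ defines a birational map on $E$, and $S$ is nonzero in all
large degrees. So the two rings have the same fraction field, and $cR_E\subset S$
for some nonzero homogeneous $c$. By (\ref{induct}),
$\eps(S_{\leq\bullet})\geq1/\Lambda_k$.

Let $y$ be a local equation for $E$. Write $\omega_F$ as
$y^\kappa\omega_E\wedge dy/y$ plus terms of higher order in $y$. Here
$\kappa\geq 1$, since $\omega_F$ is regular along $E$. If $f\in R(Y,B_Y)_j$ has
nonzero residue $\bar f$, then $f/\omega_F^j\in W_j$ has initial term
$(\bar f/\omega_E^j)y^{-j\kappa}$. These initial terms, for $j\leq m$, span the
pullback of $S_{\leq m}$ by a dominant map of degree $\kappa$. Initial terms are
limits under rescaling the coordinate $y$, and generating $s$-jets is an open
condition. Therefore $s(W_m)\geq s(S_{\leq m})$, as we want.

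It remains to treat the canonical case with $F$ invariant under $G_m$. Then
$\C(F)=\C(V)(z)$, where $V$ is a resolution of the image of $F$ in $X$, chosen
so that the pullback $L_V$ of $L$ has simple normal crossing support. Apply
Lemma \ref{forms} to the valuations that are trivial on $\C(V)$. It shows that
$\omega_F=z^{-1}\eta_V\wedge dz/z$ for a rational top form $\eta_V$ on $V$.

For a prime divisor $Q\subset V$, let $l_Q$ be its coefficient in $L_V$, with
denominator $e_Q$. Put $\Delta_V=\sum(1-1/e_Q)Q$. The invariant valuation that
extends $e_Q\ord_Q$ and has $v(z)=e_Ql_Q$ satisfies $v(Z)=0$. So
$e_Q(1+\ord_Q\eta_V-l_Q)\geq1$. This says that $\dv(\eta_V)+\Delta_V\geq L_V$,
and hence $K_V+\Delta_V$ is big.

A prime divisor of $F^\nu$ outside $\partial$ either dominates $V$, or restricts
to a multiple of $e_Q\ord_Q$ for some $Q$, by (\ref{disc}). So, for each
pluriform $\sigma\in H^0(V,\lfloor j(K_V+\Delta_V)\rfloor)$, the pluriform
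$\sigma\,(dz/z)^j$ is a section of $j(K_{F^\nu}+\partial)$. Thus $W_m$ contains
$R(V,\Delta_V)_{\leq m}$, and (\ref{induct}) completes the proof.
\end{proof}

\begin{corollary}
\label{tail}
In the canonical case, for $1\leq k<N$,
$$\frac1a+\sum_{j>k}\frac{1}{r_j-r_k}\geq\frac{1}{\Lambda_k},$$
where $1/0$ is read as $\infty$.
\end{corollary}

\begin{proof}
This is clear if $r_{k+1}\leq r_k+1$. Otherwise, combine Lemmas \ref{center} and
\ref{sub}.
\end{proof}

Any loss at the start of the induction is squared at each later step. So we
treat two-dimensional cones more precisely.

\begin{lemma}
\label{surface}
We have $\Lambda_2\leq 8$.
\end{lemma}

\begin{proof}
Here $P$ is a surface with cyclic quotient singularities, and
$H^2=\deg L\geq 1/42$. Suppose that a curve $\Gamma\subset P$ has multiplicity
$m$ at a very general point $p$, with $H\cdot\Gamma\leq m/8$. Then $\Gamma$ is
not an orbit closure. As in the previous lemma,
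$\deg(K_{\Gamma^\nu}+\partial_\infty+\partial_0)\geq 1$. The different of $H+Z$
on $\Gamma^\nu$ is effective. It has coefficient at least 1 at each point over
$H+Z$, and its degree over $p$ is at least $m(m-1)$. Since
$K_P+H+Z\sim_{\Q}H-Z$, adjunction and the Hodge index theorem give
$$1+m(m-1)\leq (H-Z+\Gamma)\cdot\Gamma\leq \frac m8+\frac{42m^2}{64}.$$
That is, $11m^2-36m+32\leq 0$. This quadratic has negative discriminant, a
contradiction.
\end{proof}

\section{Varieties with ample canonical class}
\label{sectample}

Define $b_1=1$, $b_2=5/2$, and $b_3=11$. Define $b_4,\ldots,b_9$ by the following
table. (The numbers $M_N$ will appear in the proof.)
$$\begin{array}{c|c|c}
N & \text{upper bound for }M_N & b_{N+1}\\ \hline
3 & 2820 & 1.8\times10^{4}\\
4 & 5.42\times 10^4 & 2.4\times10^{10}\\
5 & 1.47\times 10^6 & 8\times10^{22}\\
6 & 4.71\times 10^7 & 1.2\times10^{48}\\
7 & 2.2\times 10^9 & 5\times10^{98}\\
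8 & 1.4\times 10^{11} & 1.2\times10^{200}
\end{array}$$
Write $\pi_N=b_4\cdots b_N$, with $\pi_3=1$, and put $b_{N+1}=2^{N^2}\pi_N$ for
$N\geq 9$. For all $N\geq 3$, we have
\begin{equation}
\label{bsize}
1000\,b_N\leq b_{N+1},\qquad b_2\cdots b_N\leq b_{N+1},\qquad
(2N^2+2N+1)\,b_{N+1}\leq u_{N+1}^2.
\end{equation}
The first two inequalities are clear. The third can be read from the table for
$N\leq 8$. For $N\geq 9$, the number $2^{N^2+2N+3}\pi_N=2^{2N+3}b_{N+1}$ is
squared when $N$ increases by 1. For $N=9$ it is less than $2\times10^{415}$,
whereas $u_{10}^2>7\times 10^{416}$. So it is at most $u_{N+1}^2$ for all
$N\geq 9$.

\begin{lemma}
\label{numerics}
For every $N\geq 3$, we have $\Lambda_N\leq 0.99\,b_{N+1}$.
\end{lemma}

\begin{proof}
Use induction on $N$, starting from $\Lambda_1=1$ and $\Lambda_2\leq 8$. Suppose
that an $N$-dimensional cone in the canonical case has $a>0.99\,b_{N+1}$. Then
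$a\geq 990\Lambda_k$ for all $k<N$. Put $q_j=1/r_j$ and $\tau_k=\sum_{j>k}q_j$.
If $r_k\tau_k<1$, then
$\sum_{j>k}1/(r_j-r_k)\leq\tau_k/(1-r_k\tau_k)$. So Corollary \ref{tail} gives
$$1/\tau_k\leq r_k+1.002\,\Lambda_k\qquad (1\leq k<N).$$
This also holds, trivially, if $r_k\tau_k\geq1$.

Let $\theta_k=\sum_{j=k+1}^\infty1/b_j$. I claim that $\tau_k\geq\theta_k$ for
$1\leq k<N$. At the first failure, either $k=1$ or
$q_k=\tau_{k-1}-\tau_k>1/b_k$. So $r_k\leq b_k$, and hence
$1/\theta_k<b_k+1.002\,\Lambda_k$. This is false for $k=1$, since
$1/\theta_1>2.03$, and for $k=2$, since $1/\theta_2>10.9$. For $k\geq3$, the left
side is at least $0.999\,b_{k+1}$ and the right side is at most $0.993\,b_{k+1}$.
That proves the claim.

We pass from sums to products as in Soundararajan's argument
\cite{Soundararajan}. Since $1/q_j$ is nondecreasing, summation by parts and the
claim give
$$\sum_{j=i}^N\log\frac{1}{b_jq_j}\leq\sum_{j=i}^N\frac{1/b_j-q_j}{q_j}\leq0$$
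for $2\leq i\leq N$. Thus
\begin{equation}
\label{polytope}
1=q_1\geq\cdots\geq q_N,\qquad \prod_{j=i}^Nb_jq_j\geq1\quad(2\leq i\leq N).
\end{equation}
Since $(N+2)/a<0.01$, inequality (\ref{mink}) says that
$$a\leq N!\,\frac{\big(0.01+\sum_j w_jq_j\big)^n}{q_1\cdots q_N}.$$
In the variables $\log q_j$, the conditions (\ref{polytope}) define a compact
polytope, and the logarithm of the right side is convex. So it suffices to bound
the right side at a vertex.

Divide the indices into maximal blocks on which $q_j$ is constant. The product
condition for $i$ cannot be an equality if $q_{i-1}=q_i$, since that would give
$b_iq_i\leq1\leq b_{i-1}q_{i-1}$. By counting equations, at a vertex the product
condition is an equality at the start of every block except the first. So
$q_1=\cdots=q_h=1$ for some $h$, and on each later block $q_j$ is the geometric
mean of the numbers $1/b_j$ in that block.

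On such a block, $\sum w_jq_j\leq\sum w_j/b_j$. To see this, say that the block
starts at $i$ and has length $\ell$. Recall that $w_{j+1}=w_j+2$, $w_i\geq 8$,
and $b_{j+1}\geq4b_j$ for $j\geq2$. For $\ell=2$, the inequality is
$2(w_i+1)\rho\leq w_i+(w_i+2)\rho^2$, which holds for
$\rho=(b_i/b_{i+1})^{1/2}\leq1/2$. For $\ell\geq3$, it follows from
$\ell\,2^{1-\ell}(w_i+\ell-1)\leq w_i$.

We conclude that $a\leq N!\,\pi_NM_N$, where
$$M_N=\max_{1\leq h\leq N}\frac{b_{h+1}\cdots b_N}{\pi_N}\,S_h^{N-1},\qquad
S_h=0.01+\sum_{j\leq h}w_j+\sum_{h<j\leq N}\frac{w_j}{b_j}.$$
The factor in front of $S_h^{N-1}$ is $27.5$, $11$, $1$ for $h=1,2,3$, and it is
at most $1/18000$ for $h\geq4$. Evaluating gives the bounds in the table. (The
maximum occurs at $h=1$ for $N=3$, at $h=2$ for $N=4,5,6$, and at $h=3$ for
$N=7,8$.) In each row, $N!\,\pi_NM_N\leq0.99\,b_{N+1}$.

For $N\geq9$, every $S_h$ is at most $2N^2+2N+1$, and $S_1,S_2$ are less than
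half of that. So
$$N!\,M_N\leq N!\,(2N^2+2N+1)^{N-1}\leq0.99\cdot2^{N^2}.$$
The last inequality holds for $N=9$, where the middle term is less than
$4.2\times10^{23}$. From $N$ to $N+1$, that term grows by a factor at most
$8(N+1)(2N^2+6N+5)<2^{2N+1}$. Thus $a\leq0.99\,b_{N+1}$ in all cases, a
contradiction.
\end{proof}

\begin{proof}
(Theorem \ref{ample}) We can assume that the pair is klt and that $N=n+1\geq3$.
By Lemmas \ref{gauss} and \ref{numerics} and (\ref{bsize}),
$$1/\eps(L)\leq d\leq N+2+2N(N+1)\Lambda_N\leq(2N^2+2N+1)\,b_{N+1}
\leq u_{n+2}^2.\qedhere$$
\end{proof}

\begin{proof}
(Theorem \ref{limit}) Put $\Pi_N=\Lambda_1\cdots\Lambda_{N-1}$. Consider an
$N$-dimensional cone with $a\geq2\Lambda_{N-1}$. Corollary \ref{tail} gives
$r_{k+1}\leq r_k+2N\Lambda_k$, and hence $r_{k+1}\leq2N^2\Lambda_k$. So
\begin{equation}
\label{prod}
r_1\cdots r_N\leq(2N^2)^n\,\Pi_N.
\end{equation}
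By (\ref{mink}), it follows that $\Lambda_N\leq N^{O(N)}\Pi_N$, that is,
$\Pi_{N+1}\leq N^{O(N)}\Pi_N^2$. So the nonnegative sequence $2^{-N}\log\Pi_N$ is
nonincreasing up to a summable error, and it has a limit $c$. Since
$\Lambda_N=\Pi_{N+1}/\Pi_N$, the sequence $2^{-N}\log\Lambda_N$ also converges
to $c$.

Lemma \ref{gauss} gives $v_n\geq(4N^2\Lambda_N)^{-n}$. Koll\'ar's example, $n+2$
general hyperplanes in $\P^n$ with coefficients $1-1/s_0,\ldots,1-1/s_{n+1}$,
gives $v_n\leq u_{n+2}^{-n}$. So $c>0$, and hence $\Lambda_N>4\Lambda_{N-1}$ for
large $N$. For such $N$, there is an $N$-dimensional cone with
$a\geq\Lambda_N/2$. By Theorem \ref{minima} and (\ref{prod}),
$$v_n\leq N!\,(2N^2)^n\,\Pi_N\,(2/\Lambda_N)^N.$$
These two bounds show that $\log(1/v_n)$ is asymptotic to $cn2^N$. So $\gamma$
exists. It lies in $[1,2]$ by Koll\'ar's example and Theorem \ref{ample}.
\end{proof}

\section{Exceptional Fano varieties}

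Fix $n\geq2$, and put $U=u_{n+2}$ and $\delta=1/(3nU^2)$. In the Fano case, the
form $\omega_F$ may have poles, and we need a bound on singularities to handle
them. We get one by inserting Theorem \ref{ample} into arguments of
Hacon-M\textsuperscript{c}Kernan-Xu \cite[section 5]{HMX} and Birkar
\cite[section 7]{Birkar}. See \cite{HS} for related comparisons between gaps of
thresholds.

\begin{lemma}
\label{mld}
All log discrepancies of an exceptional klt Fano $n$-fold $X$ are at least
$\delta$.
\end{lemma}

\begin{proof}
Consider projective lc pairs $(V,B)$ whose coefficients are standard or are
rational numbers in $(1-\delta,1)$. Let $B^+$ be obtained by raising all
coefficients in $(1-\delta,1)$ to 1. We first prove two statements by induction
on $\dim V\leq n$. Both are trivial in dimension zero.

(i) If $V$ is $\Q$-factorial and klt, then $(V,B^+)$ is lc.

(ii) If $K_V+B\equiv0$, then $B=B^+$.

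Suppose that (i) fails, and increase $B$ toward $B^+$ up to the lc threshold.
Then some component $S$ with coefficient $b\in(1-\delta,1)$ contains an lc
center. Take a maximal lc center $V_0$ contained in $S$, and pass to a
$\Q$-factorial dlt model. Over the generic point of $V_0$, the inverse image of
$S$ consists of its birational transform $\widetilde S$ and a nonempty set of
exceptional divisors with center $V_0$. The fibers are connected, and so one of
these divisors $E$ meets $\widetilde S$ over that point. Apply adjunction to a
component of a general fiber of $E\to V_0$. We get a pair of smaller dimension,
of the kind considered, with numerically trivial log canonical class and a
coefficient $1-(1-b)/r\in(1-\delta,1)$. This contradicts (ii).

Suppose that (ii) fails, so that some component $S$ has coefficient in
$(1-\delta,1)$. Pass to a $\Q$-factorial dlt model and run a $(K_V+B-\rho S)$-MMP
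for a small $\rho>0$. It ends with a Mori fiber space on which $S$ is relatively
ample. By (i), $B^+$ is lc there. On a general fiber $G$, it gives a standard
pair whose log canonical class is numerically $-sK_G$, with
$0<s\leq\delta/(1-\delta)$. By Miyaoka-Mori \cite{MM}, $G$ is covered by curves
$\Gamma$ with $-K_G\cdot\Gamma\leq2n$. So Theorem \ref{ample} gives
$U^{-2}\leq2ns<3n\delta$, a contradiction.

Now suppose that a divisor $E$ over $X$ has log discrepancy $e<\delta$. Let
$Y\to X$ be a $\Q$-factorial model that extracts only $E$. Then $Y$ is of Fano
type. Since $X$ is exceptional, $-(K_Y+E)$ is not $\Q$-linearly equivalent to an
effective divisor. So a $-(K_Y+E)$-MMP ends with a Mori fiber space $Y'$ on which
$K_{Y'}+E'$ is relatively ample. The pair $(Y,(1-e)E)$ has a klt
$\Q$-complement, and hence so does $(Y',(1-e)E')$. It follows that $K_{Y'}+bE'$
is numerically trivial on a general fiber, for some $b\in[1-e,1)$. The pair
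$(Y',bE')$ is lc by (i), and its restriction to that fiber contradicts (ii).
\end{proof}

\begin{lemma}
\label{pole}
In the Fano case, suppose that $a\geq1$. Let $F$ be as in Lemma \ref{sub}, with
$k\leq n$ and $t\leq a$. If $\omega_F$ has a pole on $F'$, then
$$\delta\,U^{-(n-1)}\leq(4N^2a)^{k-1}\,H^k\cdot F.$$
\end{lemma}

\begin{proof}
Choose $k$ of the functions in Lemma \ref{functions} that are algebraically
independent on $F$. Their degrees are at most $2Na+1$. After blowing up $F'$
over $\partial_\infty$, they define morphisms to $\P^1$. Let $\Sigma$ be the sum
of $\partial_\infty$ and two general fibers of each morphism. Then $K_{F'}+\Sigma$
is big, because $F'-\Sigma$ has a dominant generically finite morphism to
$(\P^1-\{3\text{ points}\})^k$. As in Lemma \ref{sub}, $\Sigma$ is $\Q$-linearly
equivalent to a klt boundary. So there is a canonical model $(Y,\Sigma_Y)$.

On a common resolution $W$ of $F'$ and $Y$, let $M$ be the pullback of
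$K_Y+\Sigma_Y$ and $H_W$ the pullback of $H$. Apply Lemma \ref{sub} with
$\beta=t$. It shows that the pushforward of $M$ to $F^\nu$ is
$\preceq\beta' H|_{F^\nu}$, for a rational number
$$\beta'\leq t+2k(2Na+1)\leq4N^2a.$$
Since $M$ is nef, the negativity lemma gives $M\preceq\beta' H_W$. Therefore
$$H_W\cdot M^{k-1}\leq(4N^2a)^{k-1}\,H^k\cdot F.$$

I claim that $\omega_F$ has a pole along some divisor of $Y$. Let $v$ be the
valuation of a pole on $F'$. By Lemma \ref{forms}, $v(H)>0$. Over $Y-\Sigma_Y$,
the divisor $H_W$ is effective, exceptional, and relatively nef, hence zero. So
the center of $v$ on $Y$ lies in $\Sigma_Y$. If the claim fails, then
$G=\dv(\omega_F)+\Sigma_Y$ is a $\Q$-Cartier divisor on $Y$ with $G\geq\Sigma_Y$.
It follows that $A_{\omega_F}(v)=A_{Y,\Sigma_Y}(v)+v(G)>0$, a contradiction.

Let $E\subset Y$ be such a pole. By Lemmas \ref{forms} and \ref{mld}, its
coefficient in $H_W$ is at least $\delta$. In particular, it is a component of
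$\Sigma_Y$. Theorem \ref{ample} for $(E^\nu,\Diff)$ gives
$$E\cdot(K_Y+\Sigma_Y)^{k-1}\geq u_{k+1}^{-2(k-1)}\geq U^{-(n-1)}.$$
(For $k=1$, the left side is 1.) So $H_W\cdot M^{k-1}\geq\delta\,U^{-(n-1)}$.
\end{proof}

\begin{proof}
(Theorem \ref{fano}) By Lemma \ref{gauss}, it suffices to show that
$d\leq U^{n+4}$. We can assume that $a\geq1$, so that $d\leq4N^2a$. We will
prove that
\begin{equation}
\label{abound}
a\leq6n\,N!\,(8N^3)^{n-1}\,U^{n+2}.
\end{equation}

Let $k$ be the first index with $r_{k+1}>2r_k+Nb_{k+1}$, or let $k=N$ if there is
none. By induction, $r_j\leq2Nb_j$ for $2\leq j\leq k$. So (\ref{bsize}) gives
$$r_1\cdots r_k\leq(2N)^{k-1}b_{k+1}.$$
Here $b_{k+1}\leq U$ if $k<N$, and $b_{N+1}\leq U^2$. If $k=N$, then (\ref{mink})
gives $a\leq N!\,(8N^3)^nU^2$, which implies (\ref{abound}).

Suppose that $k<N$. Then $\sum_{j>k}1/(\lambda_j-\lambda_k)<a/b_{k+1}$. So Lemma
\ref{center} gives a $k$-dimensional pure lc center $F$ with $t<a/b_{k+1}$ and
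$\eps(H|_F)\leq1/a$. Recall that $\Lambda_k\leq b_{k+1}$. If $\omega_F$ were
regular, then Lemma \ref{sub} with $\beta=t$ would give
$\eps(H|_F)\geq1/(t\Lambda_k)>1/a$. So $\omega_F$ has a pole.

We have $\lambda_j\geq2\lambda_k$ for $j>k$. By Lemma \ref{center}(c) and Theorem
\ref{minima},
$$H^k\cdot F\leq2^{N-k}N!\,\lambda_1\cdots\lambda_k
\leq2^{N-k}N!\,(2N)^{k-1}\,U\,a^{-k}.$$
Lemma \ref{pole} now gives $a\leq3n\,2^{N-k}N!\,(8N^3)^{k-1}U^{n+2}$, which again
implies (\ref{abound}).

Thus $d\leq4N^2a\leq3\,N!\,(8N^3)^n\,U^{n+2}$. Finally,
$3\,N!\,(8N^3)^n\leq U^2$. For $n=2$, this says that $839808\leq1806^2$. When $n$
increases by 1, the left side is at most squared, while the right side is at
least squared. So $d\leq U^{n+4}$.
\end{proof}

\end{document}
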